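\documentclass[reqno,12pt]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{assert}[thm]{Assertion}
\numberwithin{equation}{section}

\title[Uniform property $\Gamma$ of crossed products]{Uniform property
$\Gamma$ of the crossed product of a $C^*$-algebra by an infinite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Kerr and Szab\'o proved in \cite{KS} that the crossed product of a free
action of an infinite amenable group on a compact metrizable space $X$ has
uniform property $\Gamma$, provided the action has the small boundary
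property. Recall that uniform property $\Gamma$, introduced in \cite{CETWW},
is a form of tracial divisibility. It asks that the unit can be cut into any
number of pieces which almost commute with a given finite set and share
every trace evenly, the errors being small for all traces at once. For
nuclear $C^*$-algebras it is the property which allows results about von
Neumann algebras to be used uniformly over the trace space, \cite{CETW},
\cite{CC}, and this has made it a central question which nuclear
$C^*$-algebras have it, cf. \cite{CETW}, \cite{STW}. The crossed products of
actions without the small boundary property are a natural test case. They
need not be $\mathcal Z$-stable, \cite{GK}, and for minimal homeomorphisms
they never are, \cite{O2}. Moreover, by \cite{KLTV} the required pieces can
then not be found inside $C(X)$.

In \cite{V} Vaccaro obtained uniform property $\Gamma$ without the small
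boundary property. His theorem applies to free minimal actions which have
the uniform Rokhlin property and a crossed product of stable rank one, and in
particular to free minimal actions of $\mathbb Z^d$. It is not known whether
the uniform Rokhlin property holds for the free minimal actions of a general
amenable group. More recently it was shown in \cite{O1} that a simple,
separable, unital, infinite-dimensional, nuclear and stably finite
$C^*$-algebra has uniform property $\Gamma$ when its uniform tracial
ultrapower has real rank zero. Both results deduce the property from
simplicity together with a condition on a rank.

The aim of this paper is to settle the question for free actions of all
infinite amenable groups. It turns out that towers, ranks and simplicity can
all be dispensed with, and that the algebra on which the group acts need not
be commutative. In the following $A \rtimes_{\alpha} G$ is the reduced
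crossed product and $u_g$, $g \in G$, are its canonical unitaries. The precise
definition of uniform property $\Gamma$ is recalled in Section 2.

\begin{thm}\label{main} Let $\alpha$ be an action of a countably infinite
group $G$ on a separable unital $C^*$-algebra $A$. Assume that
\begin{enumerate}
\item[i)] $A \rtimes_{\alpha} G$ is nuclear and has a trace state, and
\item[ii)] $\tau(au_g) = 0$ for every trace state $\tau$ of
$A \rtimes_{\alpha} G$, every $a \in A$ and every $g \neq 1$.
\end{enumerate}
Then $A \rtimes_{\alpha} G$ has uniform property $\Gamma$.
\end{thm}

Condition i) holds when $G$ is amenable and $A$ is nuclear with a trace
state. Some condition like ii) is needed, as the trivial action on
$\mathbb C$ shows. It is satisfied when for each invariant trace state
$\omega$ of $A$ and each $g \neq 1$ the extension of $\alpha_g$ to
$\pi_{\omega}(A)''$ is properly outer. Indeed, the image $x$ of $u_g$ under
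the trace preserving conditional expectation onto $\pi_{\tau}(A)''$
satisfies $xa = \alpha_g(a)x$ for all $a \in A$, so it must then be zero. For
commutative $A$ we get the following.

\begin{cor}\label{free} Let $G$ be a countably infinite amenable group
acting on a non-empty compact metrizable space $X$. Assume that the action is
free or, more generally, that the fixed point set of each $g \neq 1$ is a
null set for every invariant probability measure. Then $C(X) \rtimes G$ has
uniform property $\Gamma$.
\end{cor}

There is here no assumption of minimality and none about the dimension of
$X$ or the mean dimension of the action. Topologically free actions with
fixed point sets of positive measure are not covered.

A separable unital nuclear $C^*$-algebra with uniform property $\Gamma$ is
uniformly McDuff by Theorem 4.6 of \cite{CETW}, and by the classification
theorem of \cite{CC} its uniform tracial completion is determined up to
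isomorphism by its trace simplex. Thus for the actions in Corollary
\ref{free} the uniform tracial completion of $C(X) \rtimes G$ remembers the
simplex of invariant measures and nothing else about the group, the space or
the action.

One step of the proof resembles an argument of Thomsen. In \cite{Th} he
needs an element of a crossed product which is large for every trace on a
non-simple algebra, and he has only elements which are large for some of the
traces. He uses compactness of the trace space to fix a finite number of
pieces in advance, and then gives each piece a group element of its own, so
that the contributions add up. We also add up finitely many pieces, which
come from the hyperfiniteness of the von Neumann algebra of each trace. What
is new is that the sum must be almost central, and a single group element
may lose the piece it carries. We therefore attach to each piece a large set
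of quotients $g_{\lambda}^{-1}g_{\mu}$. The quantities to be estimated are
inner products of a vector depending on $\lambda$ with a vector depending on
$\mu$, and a quasi-random distribution of the pairs $(\lambda,\mu)$ among the
pieces is then correct for all traces simultaneously.

The remaining tools are known ones. The passage from one trace to all traces
by convex combinations of order zero maps is modelled on \cite{HKW}, Lemma
\ref{mixing} is the usual discrepancy estimate for a character table, the
fourth moment bound in Lemma \ref{fourth} is an elementary martingale
estimate of the kind studied in \cite{PX}, and the last step is Lindeberg's
proof of the central limit theorem.

\section{Almost central elements of variance one}

Let $B$ be a separable unital $C^*$-algebra whose set $T(B)$ of trace states
is non-empty. For $\tau \in T(B)$ we set $\|b\|_{\tau} = \tau(b^*b)^{1/2}$,
and we write $[a,b] = ab-ba$.

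\begin{defn}\label{gamma} $B$ has \emph{uniform property $\Gamma$} when the
following holds: For every finite set $F \subseteq B$, every
$m \in \mathbb N$ and every $\epsilon > 0$ there are mutually orthogonal
positive contractions $p_1,p_2,\dots,p_m \in B$ such that
$$
\left\|p_i - p_i^2\right\|_{\tau} \leq \epsilon, \qquad
\left\|[p_i,a]\right\|_{\tau} \leq \epsilon, \qquad
\left|\tau(p_ia) - \frac{1}{m}\tau(a)\right| \leq \epsilon
$$
for all $i$, all $a \in F$ and all $\tau \in T(B)$.
\end{defn}

This is the definition from \cite{CETWW}, written out without ultrapowers,
cf. \cite{CETW}.

In the rest of the paper $B = A \rtimes_{\alpha} G$ is as in Theorem
\ref{main}. Most of the work goes into the following proposition. It is
essential that the constant $C$ in it does not depend on $S$ and $\kappa$.

\begin{prop}\label{variance} Let $F \subseteq B$ be a finite set of
self-adjoint contractions and let $0 < \epsilon \leq 1$. There is a constant
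$C$ with the property that for every finite set $S \subseteq B$ and every
$\kappa > 0$ there is a self-adjoint element $h \in B$ such that
$\|h\| \leq C$ and
\begin{align}
|\tau(hs)| &\leq \kappa, \label{h1}\\
\left|\tau(h^2s) - \tau(s)\right| &\leq \epsilon \|s\|_{\tau} + \kappa,
\label{h2}\\
\left\|[h,a]\right\|_{\tau} &\leq \epsilon \label{h3}
\end{align}
for all $s \in S$, $a \in F$ and $\tau \in T(B)$.
\end{prop}

Nuclearity enters only through the injectivity of the von Neumann algebras
$\pi_{\tau}(B)''$ and the next theorem, for which we refer to \cite{C} and
Chapter XVI of \cite{Ta}.

\begin{thm}\label{connes}(A. Connes) An injective von Neumann algebra of
type $\mathrm{II}_1$ with separable predual is isomorphic to the tensor
product of its center with the hyperfinite $\mathrm{II}_1$-factor.
\end{thm}

By an \emph{order zero map} we mean a completely positive contraction
$\varphi$ which preserves orthogonality and is defined on a finite
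dimensional $C^*$-algebra. For such a map $\varphi(1)$ commutes with the
range and $\varphi(x)\varphi(y) = \varphi(1)\varphi(xy)$, \cite{WZ}. An order
zero map into a quotient $C^*$-algebra lifts to an order zero map, because
cones over finite dimensional $C^*$-algebras are projective, \cite{L},
\cite{WZ}.

When elements $g_1,g_2, \dots, g_N \in G$ are given we write $u_{\lambda}$
for $u_{g_{\lambda}}$.

\begin{lemma}\label{pieces} Let $F \subseteq B$ be a finite set and let
$\epsilon > 0$. There is an $L \in \mathbb N$, and for each
$l = 1,2,\dots,L$ a number $\eta_l > 0$, a positive contraction $z_l \in A$
and contractions $b_{l,k}, c_{l,k} \in B$, $k = 1,2,\dots,n_l$, such that the
following holds. Let $N \in \mathbb N$ and $g_1, \dots, g_N \in G$ be
arbitrary, and set
\begin{equation}\label{xdef}
\rho_l = \Big(\eta_l + \frac{1}{N}\sum_{\nu=1}^N
u_{\nu}z_lu_{\nu}^*\Big)^{-1/2} \in A, \qquad
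x^l_{\lambda\mu} = \sum_{k=1}^{n_l}
b_{l,k}\,u_{\lambda}^*\rho_l u_{\mu}\,c_{l,k}
\end{equation}
for $1 \leq \lambda,\mu \leq N$. Then
\begin{enumerate}
\item[1)] $\big(x^l_{\lambda\mu}\big)^2 = 0$ for all $l,\lambda,\mu$,
\item[2)] the element
$$
V = \frac{1}{N^2}\sum_{l,\lambda,\mu}
\left(x^{l\,*}_{\lambda\mu}x^l_{\lambda\mu} +
x^l_{\lambda\mu}x^{l\,*}_{\lambda\mu}\right)
$$
satisfies $V \leq 1$ and $\tau(1-V) \leq \epsilon$ for all $\tau \in T(B)$,
and
\item[3)] $N^{-2}\sum_{l,\lambda,\mu}
\big\|[x^l_{\lambda\mu},a]\big\|_{\tau}^2 \leq \epsilon$ for all $a \in F$ and
all $\tau \in T(B)$.
\end{enumerate}
\end{lemma}

\begin{proof} a) By a \emph{chart} we shall mean a collection consisting of
natural numbers $m$ and $n$, a number $\eta > 0$, an order zero map
$\varphi : \bigoplus_{i=1}^m M_{2n} \to B$, positive contractions
$z_1, \dots, z_m \in A$, and scalar matrices $d^i(a) \in M_n$ for
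$1 \leq i \leq m$ and $a \in F$. Given a chart, let $e^i_{pq}$,
$1 \leq p,q \leq 2n$, be the images under $\varphi$ of the matrix units of the
$i$'th summand and put $f_i = \sum_p e^i_{pp}$. The $f_i$'s are mutually
orthogonal positive contractions and
\begin{equation}\label{units}
e^i_{pq}e^i_{p'q'} = \delta_{q,p'}f_ie^i_{pq'} .
\end{equation}
For $a \in F$, $1 \leq k \leq n$ and $1 \leq p \leq 2n$, set
$$
\beta^i_{kp}(a) = ae^i_{kp} - \sum_{j=1}^n d^i(a)_{jk}\,e^i_{jp}, \qquad
\gamma^i_{pk}(a) = e^i_{p,n+k}\,a - \sum_{j=1}^n d^i(a)_{kj}\,e^i_{p,n+j} .
$$
We define continuous affine real functions on $T(B)$ by
\begin{align*}
\Delta_0(\tau) &= m\eta + 1 - \sum_{i=1}^m \tau(z_i) +
2\sum_{i=1}^m \tau\left(z_i(1-f_i^2)\right), \\
\Delta_a(\tau) &= \frac{1}{n}\sum_{i,k,p}
\left(\big\|\beta^i_{kp}(a)\big\|_{\tau}^2 +
\big\|\gamma^i_{pk}(a)\big\|_{\tau}^2\right),
\end{align*}
and we call $\Delta = \Delta_0 + \sum_{a \in F}\Delta_a$ the \emph{defect} of
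the chart.

\smallskip

b) Fix a chart and elements $g_1, \dots, g_N \in G$. Put
$Z_i = \frac{1}{N}\sum_{\nu} u_{\nu}z_iu_{\nu}^*$ and
$$
w^i_{\lambda\mu} =
z_i^{1/2}u_{\lambda}^*(\eta + Z_i)^{-1/2}u_{\mu}z_i^{1/2}, \qquad
x^{ipq}_{\lambda\mu} = \frac{1}{\sqrt{2n}}\sum_{k=1}^n
e^i_{kp}\,w^i_{\lambda\mu}\,e^i_{q,n+k},
$$
where $1 \leq p,q \leq 2n$. This is a family of the form (\ref{xdef}), indexed
by the triples $l = (i,p,q)$, and it has property 1) because of
(\ref{units}). Let $V$ be the corresponding element from 2). We claim that
\begin{equation}\label{chart}
V \leq 1, \qquad \tau(1-V) \leq \Delta_0(\tau), \qquad
\frac{1}{N^2}\sum_{i,p,q,\lambda,\mu}
\big\|[x^{ipq}_{\lambda\mu},a]\big\|_{\tau}^2 \leq \Delta_a(\tau)
\end{equation}
for all $\tau \in T(B)$ and $a \in F$. In particular, $\Delta_0 \geq 0$.

Since $w^{i\,*}_{\lambda\mu} = w^i_{\mu\lambda}$ we can define
\begin{align*}
r_i &= \frac{1}{N^2}\sum_{\lambda,\mu} w^{i\,*}_{\lambda\mu}w^i_{\lambda\mu}
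= \frac{1}{N^2}\sum_{\lambda,\mu} w^i_{\lambda\mu}w^{i\,*}_{\lambda\mu}, \\
v_i &= \frac{1}{N^2}\sum_{\lambda,\mu}
w^{i\,*}_{\lambda\mu}f_i^2w^i_{\lambda\mu}
= \frac{1}{N^2}\sum_{\lambda,\mu} w^i_{\lambda\mu}f_i^2w^{i\,*}_{\lambda\mu} .
\end{align*}
Summation over $\lambda$ gives
$$
r_i = \frac{1}{N}\sum_{\mu}
z_i^{1/2}u_{\mu}^*Z_i(\eta + Z_i)^{-1}u_{\mu}z_i^{1/2} .
$$
Hence $0 \leq v_i \leq r_i \leq z_i \leq 1$ and
$$
\tau(r_i) = \tau\left(Z_i^2(\eta+Z_i)^{-1}\right) \geq \tau(Z_i) - \eta =
\tau(z_i) - \eta .
$$
As $\tau(v_i) = \tau(r_if_i^2)$ it follows that
\begin{equation}\label{lower}
\begin{split}
\tau\left(v_if_i^2\right) &= \tau(r_i) - \tau\left(r_i(1-f_i^2)\right) -
\tau\left(v_i(1-f_i^2)\right) \\
&\geq \tau(z_i) - \eta - 2\tau\left(z_i(1-f_i^2)\right).
\end{split}
\end{equation}
In the next formulas we suppress the indices $i,\lambda,\mu$. By
(\ref{units}),
\begin{align*}
x^{pq\,*}x^{pq} &= \frac{1}{2n}\sum_{k=1}^n
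e_{n+k,q}\,w^*fe_{pp}w\,e_{q,n+k}, \\
x^{pq}x^{pq\,*} &= \frac{1}{2n}\sum_{k=1}^n e_{kp}\,wfe_{qq}w^*e_{pk} .
\end{align*}
We sum over $p$ and $q$, average over $\lambda$ and $\mu$, and get
$$
V = \frac{1}{2n}\sum_{i=1}^m\sum_{p,q=1}^{2n} e^i_{pq}v_ie^i_{qp} .
$$
Therefore $V \leq \sum_i f_i^2 \leq 1$ and
$\tau(V) = \sum_i \tau(v_if_i^2)$. Together with (\ref{lower}) this proves the
first two inequalities in (\ref{chart}). To obtain the third, observe that
$\sqrt{2n}\,[a,x^{pq}] = X^{pq} - Y^{pq}$, where
$$
X^{pq} = \sum_{k=1}^n \beta_{kp}(a)\,w\,e_{q,n+k}, \qquad
Y^{pq} = \sum_{k=1}^n e_{kp}\,w\,\gamma_{qk}(a),
$$
because the terms which involve $d(a)$ cancel. By (\ref{units}),
\begin{align*}
\sum_q X^{pq}X^{pq\,*} &= \sum_k \beta_{kp}(a)\,wf^2w^*\beta_{kp}(a)^*, \\
\sum_p Y^{pq\,*}Y^{pq} &= \sum_k \gamma_{qk}(a)^*w^*f^2w\,\gamma_{qk}(a) .
\end{align*}
On averaging over $\lambda$ and $\mu$ both $wf^2w^*$ and $w^*f^2w$ turn into
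$v_i \leq 1$. The third inequality in (\ref{chart}) follows now from
$\|X-Y\|_{\tau}^2 \leq 2\|X\|_{\tau}^2 + 2\|Y\|_{\tau}^2$.

\smallskip

c) We show next that for each $\tau \in T(B)$ there is a chart with
$\Delta(\tau) < \epsilon$. Let $\mathcal M = \pi_{\tau}(B)''$, and denote the
normal extension of $\tau$ again by $\tau$. Then $\mathcal M$ is finite and
injective with separable predual. By ii) the unitaries $u_g$ are orthonormal
with respect to every trace state of $B$. Since $G$ is infinite this rules out
non-zero finite dimensional representations of $B$, so $\mathcal M$ is of
type $\mathrm{II}_1$.

The center of $\mathcal M$ is contained in $\pi_{\tau}(A)''$. To see this let
$z$ be a central projection and $E : \mathcal M \to \pi_{\tau}(A)''$ the trace
preserving conditional expectation. Condition ii) applies to $\tau$ as well
as to the positive trace $b \mapsto \tau(z\pi_{\tau}(b))$, so both $E(z)$ and
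$z$ are orthogonal in $L^2(\mathcal M,\tau)$ to $\pi_{\tau}(Au_g)$ when
$g \neq 1$. Since $z - E(z)$ is also orthogonal to $\pi_{\tau}(A)$, it is
zero.

The hyperfinite $\mathrm{II}_1$-factor is the infinite tensor product of
copies of $M_2$. By Theorem \ref{connes} we can therefore find central
projections $\bar z_1, \dots, \bar z_m$ with sum $1$ and a unital copy of
$M_{2n} = M_2 \otimes M_n$ in $\mathcal M$ such that each $\pi_{\tau}(a)$,
$a \in F$, is as close as we wish in $\|\cdot\|_{\tau}$ to an element of the
form $\bar a = \sum_i \bar z_i\left(1 \otimes d^i(a)\right)$. We arrange that
$4\sum_{a\in F}\|\pi_{\tau}(a) - \bar a\|_{\tau}^2 < \epsilon/2$, and we take
$\eta = \epsilon/2m$. Let
$\bar\varphi : \bigoplus_{i=1}^m M_{2n} \to \mathcal M$ be the
$*$-homomorphism $(y_i) \mapsto \sum_i \bar z_iy_i$, with matrix units
$\bar e^i_{pq}$. If the defect is computed in $\mathcal M$, from $\bar\varphi$
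and the $\bar z_i$'s, we find that $\Delta_0(\tau) = m\eta$,
$$
\beta^i_{kp}(a) = (\pi_{\tau}(a) - \bar a)\,\bar e^i_{kp}, \qquad
\gamma^i_{pk}(a) = \bar e^i_{p,n+k}\,(\pi_{\tau}(a) - \bar a),
$$
and hence $\Delta_a(\tau) \leq 4\|\pi_{\tau}(a) - \bar a\|_{\tau}^2$. The
total is less than $\epsilon$.

The bounded sequences in $B$ whose images in $\mathcal M$ converge in
$\|\cdot\|_{\tau}$ form a $C^*$-algebra, and by Kaplansky's density theorem
the limit map takes it onto $\mathcal M$. By lifting $\bar\varphi$ we get
order zero maps $\varphi_j$ into $B$ such that $\pi_{\tau}\circ\varphi_j$
converges pointwise to $\bar\varphi$ in $\|\cdot\|_{\tau}$. Since
$\bar z_i \in \pi_{\tau}(A)''$ there are also positive contractions
$z_{i,j} \in A$ with $\lim_j \|\pi_{\tau}(z_{i,j}) - \bar z_i\|_{\tau} = 0$.
Multiplication is continuous in $\|\cdot\|_{\tau}$ on bounded sets, so for
large $j$ the chart given by $\varphi_j$ and the $z_{i,j}$'s has
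$\Delta(\tau) < \epsilon$.

\smallskip

d) By c) and the compactness of $T(B)$ there are finitely many charts whose
defects $\Delta^1, \dots, \Delta^J$ satisfy $\min_j \Delta^j(\tau) < \epsilon$
for all $\tau \in T(B)$. The image of $T(B)$ under
$(\Delta^1,\dots,\Delta^J)$ is a compact convex subset of $\mathbb R^J$ which
is disjoint from $[\epsilon,\infty)^J$. A separating hyperplane provides
numbers $t_j \geq 0$ with sum $1$ such that
$\sum_j t_j\Delta^j \leq \epsilon$ on $T(B)$. Multiply the family of the
$j$'th chart by $\sqrt{t_j}$ and take the disjoint union of the resulting $J$
families. It is of the form (\ref{xdef}), it has property 1), and 2) and 3)
follow from (\ref{chart}).
\end{proof}

In Lemma \ref{pieces} every piece uses all the pairs $(\lambda,\mu)$, so the
pieces may cancel if they are added. The next lemma divides the pairs between
them.

\begin{lemma}\label{mixing} Let $L \in \mathbb N$ and $\delta > 0$. There are
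$N,P \in \mathbb N$ and sets $E_1,\dots,E_L \subseteq \{1,\dots,N\}^2$ with
the following properties. The $2L$ sets $E_l$ and
$\{(\mu,\lambda) : (\lambda,\mu) \in E_l\}$ are mutually disjoint, and
$$
\Big|\frac{P}{N^2}\sum_{(\lambda,\mu) \in E_l}
\langle \xi_{\lambda},\zeta_{\mu}\rangle -
\frac{1}{N^2}\sum_{\lambda,\mu=1}^N
\langle \xi_{\lambda},\zeta_{\mu}\rangle \Big| \leq
\delta\,\max_{\lambda}\|\xi_{\lambda}\|\,\max_{\mu}\|\zeta_{\mu}\|
$$
for all $l$ and all vectors $\xi_{\lambda},\zeta_{\mu}$ in a Hilbert space.
\end{lemma}

\begin{proof} Let $P > 2L$ be a prime and choose $d$ so large that
$N = P^{2d}$ satisfies $P \leq \delta\sqrt{N}$. Identify $\{1,\dots,N\}$ with
$(\mathbb Z/P\mathbb Z)^{2d}$, let $\sigma$ be a non-degenerate alternating
bilinear form on this vector space, and set
$E_l = \{(\lambda,\mu) : \sigma(\lambda,\mu) = l\}$. The statement about
disjointness holds because $\pm 1, \dots, \pm L$ are distinct modulo $P$. With
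$\theta = \exp(2\pi i/P)$ we have
$$
P\,1_{E_l}(\lambda,\mu) - 1 =
\sum_{t=1}^{P-1}\theta^{-tl}\,\theta^{t\sigma(\lambda,\mu)} .
$$
Each of the matrices $\big(\theta^{t\sigma(\lambda,\mu)}\big)_{\lambda,\mu}$
is $\sqrt{N}$ times a unitary, so the matrix on the left has norm at most
$P\sqrt{N} \leq \delta N$. The quantity to be estimated is therefore at most
$\delta N^{-1}\big(\sum_{\lambda}\|\xi_{\lambda}\|^2\big)^{1/2}
\big(\sum_{\mu}\|\zeta_{\mu}\|^2\big)^{1/2}$.
\end{proof}

\begin{lemma}\label{sidon} Let $N \in \mathbb N$, let $S \subseteq B$ be a
finite set and let $\kappa > 0$. There are $g_1,\dots,g_N \in G$ such that
$$
\left|\tau\left(u_{\lambda}^*cu_{\mu}s\right)\right| \leq \kappa
\quad \text{and} \quad
\left|\tau\left(u_{\lambda}^*cu_{\mu}\,s\,
u_{\lambda'}^*c'u_{\mu'}\,s'\right)\right| \leq \kappa
$$
for all $\tau \in T(B)$, all $s,s' \in S$ and all contractions $c,c' \in A$,
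whenever $\lambda \neq \mu$, $\lambda' \neq \mu'$ and
$\{\lambda,\mu\} \neq \{\lambda',\mu'\}$.
\end{lemma}

\begin{proof} By approximation in norm it suffices to make the traces vanish
when $S \subseteq \sum_{k \in K}Au_k$ for a finite set $K \subseteq G$. By ii)
they do so if none of the equations
$$
g_{\lambda}^{-1}g_{\mu}k = 1, \qquad
g_{\lambda}^{-1}g_{\mu}k\,g_{\lambda'}^{-1}g_{\mu'}k' = 1
$$
holds, where $k,k' \in K$ and the indices are as in the statement. In each of
these finitely many equations one of the unknowns occurs exactly once. For a
finite set $\Omega \subseteq G$ each equation has therefore at most
$|\Omega|^{N-1}$ solutions in $\Omega^N$. Since $G$ is infinite we can take
$|\Omega|$ larger than the number of equations, and then some element of
$\Omega^N$ solves none of them.
\end{proof}

\emph{Proof of Proposition \ref{variance}}: Apply Lemma \ref{pieces} to $F$
and $\epsilon^2/16$. Choose $\delta > 0$ such that
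$\delta\sum_l n_l^2\eta_l^{-1} \leq \epsilon^2/64$, take $N$, $P$ and
$E_1, \dots, E_L$ from Lemma \ref{mixing}, and set
$$
C = 2N\sqrt{P}\sum_{l=1}^L n_l\eta_l^{-1/2} .
$$
For $g_1, \dots, g_N \in G$, to be specified below, put
$$
h^l_{\lambda\mu} = x^l_{\lambda\mu} + x^{l\,*}_{\lambda\mu}, \qquad
h = \frac{\sqrt{P}}{N}\sum_{l=1}^L\sum_{(\lambda,\mu) \in E_l}
h^l_{\lambda\mu} .
$$
Then $h = h^*$, and $\|h\| \leq C$ since $\|\rho_l\| \leq \eta_l^{-1/2}$.

When the sum defining $h$ is inserted in $\tau(h^2s)$ or in
$\|[h,a]\|_{\tau}^2$ we get diagonal terms, in which the same summand occurs
twice, and mixed terms. We consider first the diagonal terms. For
$s,s' \in B$ the trace property gives
$$
\tau\left(x^{l\,*}_{\lambda\mu}\,s\,x^l_{\lambda\mu}\,s'\right) =
\sum_{k,k'=1}^{n_l}\tau\Big(
\big(\rho_lu_{\lambda}\,b_{l,k}^*sb_{l,k'}\,u_{\lambda}^*\rho_l\big)
\big(u_{\mu}\,c_{l,k'}s'c_{l,k}^*\,u_{\mu}^*\big)\Big).
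$$
Each term on the right is the inner product in $L^2(B,\tau)$ of a vector which
does not depend on the index $\mu$ and has norm at most
$\eta_l^{-1}\|s\|_{\tau}$, with a vector which does not depend on the index
$\lambda$ and has norm at most $\|s'\|_{\tau}$. By Lemma \ref{mixing} and the
choice of $\delta$,
\begin{equation}\label{replace}
\begin{split}
\Big|\frac{P}{N^2}\sum_l\sum_{(\lambda,\mu)\in E_l}
\tau\left(x^{l\,*}_{\lambda\mu}sx^l_{\lambda\mu}s'\right) -
\frac{1}{N^2}\sum_{l,\lambda,\mu}
\tau\left(x^{l\,*}_{\lambda\mu}sx^l_{\lambda\mu}s'\right)\Big|
\leq \frac{\epsilon^2}{64}\|s\|_{\tau}\|s'\|_{\tau} .
\end{split}
\end{equation}
Property 1) of Lemma \ref{pieces} shows that
$\big(h^l_{\lambda\mu}\big)^2 = x^{l\,*}_{\lambda\mu}x^l_{\lambda\mu} +
x^l_{\lambda\mu}x^{l\,*}_{\lambda\mu}$. Using (\ref{replace}) for the pairs
$(1,s)$ and $(s,1)$ we see that the sum of the diagonal terms in $\tau(h^2s)$
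differs from $\tau(Vs)$ by at most $\frac{\epsilon^2}{32}\|s\|_{\tau}$. By
property 2),
$\|1-V\|_{\tau}^2 \leq \tau(1-V) \leq \epsilon^2/16$. Hence this sum differs
from $\tau(s)$ by at most $\epsilon\|s\|_{\tau}$.

Let $a \in F$. For any $x \in B$ we have
$\|[x+x^*,a]\|_{\tau}^2 \leq 4\|[x,a]\|_{\tau}^2$ and
$$
\|[x,a]\|_{\tau}^2 = \tau(x^*xa^2) - 2\tau(x^*axa) + \tau(x^*a^2x) .
$$
It follows from (\ref{replace}) and property 3) that the sum of the diagonal
terms in $\|[h,a]\|_{\tau}^2$ is at most
$$
4\left(\frac{\epsilon^2}{16} + 4\cdot\frac{\epsilon^2}{64}\right) =
\frac{\epsilon^2}{2} .
$$
These estimates hold for every choice of $g_1, \dots, g_N$.

Now let $S$ and $\kappa$ be given, and put
$S' = S \cup \{1\} \cup F \cup \{a^2 : a \in F\}$. The number $\tau(hs)$ and
all the mixed terms are linear combinations, with coefficients that have
already been fixed, of the numbers
\begin{equation}\label{mixed}
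\tau\left(h^l_{\lambda\mu}s\right) \quad \text{and} \quad
\tau\left(h^l_{\lambda\mu}\,s\,h^{l'}_{\lambda'\mu'}\,s'\right), \qquad
s,s' \in S',
\end{equation}
where $(\lambda,\mu) \in E_l$, $(\lambda',\mu') \in E_{l'}$ and
$(l,\lambda,\mu) \neq (l',\lambda',\mu')$. The disjointness in Lemma
\ref{mixing} ensures that $\lambda \neq \mu$, $\lambda' \neq \mu'$ and
$\{\lambda,\mu\} \neq \{\lambda',\mu'\}$. The element $h^l_{\lambda\mu}$ is a
sum of $2n_l$ terms of the form $bu_{\lambda}^*\rho_lu_{\mu}c$ or
$bu_{\mu}^*\rho_lu_{\lambda}c$, with $b$ and $c$ from a finite set which does
not depend on $g_1, \dots, g_N$. The element $\rho_l$ does depend on
$g_1,\dots,g_N$, but it lies in $A$ and has norm at most $\eta_l^{-1/2}$, and
Lemma \ref{sidon} is uniform over the unit ball of $A$. That lemma allows us
therefore to choose $g_1, \dots, g_N$ such that all the numbers
(\ref{mixed}) are as small as we like, uniformly in $\tau$. We make them so
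small that (\ref{h1}) holds, and such that the mixed terms contribute at most
$\kappa$ to $\tau(h^2s)$ for $s \in S$ and at most $\epsilon^2/2$ to
$\|[h,a]\|_{\tau}^2$ for $a \in F$. Then (\ref{h2}) and (\ref{h3}) hold as
well. \qed

\section{Proof of the main result}

The element $h$ of Proposition \ref{variance} could be large on a
projection of small trace and negligible elsewhere, in which case it would
not divide anything. We remove this possibility by adding many such elements.

\begin{lemma}\label{fourth} Let $F \subseteq B$ be a finite set and let
$\epsilon > 0$. There is a self-adjoint element $y \in B$ such that
$\tau(y^4) \leq \exp(9)$ and
$$
|\tau(ya)| \leq \epsilon, \qquad
\left|\tau(y^2a) - \tau(a)\right| \leq \epsilon, \qquad
\|[y,a]\|_{\tau} \leq \epsilon
$$
for all $a \in F$ and all $\tau \in T(B)$.
\end{lemma}

\begin{proof} We may assume that $F$ consists of self-adjoint contractions
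and that $\epsilon \leq 1$. Let $C$ be the constant which Proposition
\ref{variance} gives for $F$ and $\epsilon/2$. Choose a natural number
$M \geq 6C^4$ and set $\kappa = \epsilon^2/(24M)$. We construct self-adjoint
elements $y_0 = 0, y_1, \dots, y_M$ recursively. When $y = y_{j-1}$ has been
found, let $h$ be given by the proposition for $\kappa$ and
$$
S = F \cup \{y^2,y^3\} \cup \{ya + ay : a \in F\} \cup
\left\{\big[a,[y,a]^*\big] : a \in F\right\},
$$
and set $d = M^{-1/2}h$ and $y_j = y + d$. For $a \in F$ we have
\begin{align*}
\tau(y_j^2a) &= \tau(y^2a) + \tau\big(d(ya+ay)\big) + \tau(d^2a), \\
\|[y_j,a]\|_{\tau}^2 &= \|[y,a]\|_{\tau}^2 +
2\operatorname{Re}\tau\left(d\big[a,[y,a]^*\big]\right) +
\|[d,a]\|_{\tau}^2 .
\end{align*}
It follows from (\ref{h1}), (\ref{h2}) and (\ref{h3}) that
\begin{align*}
|\tau(y_ja) - \tau(ya)| &\leq \kappa, \\
\Big|\tau(y_j^2a) - \tau(y^2a) - \frac{1}{M}\tau(a)\Big| &\leq
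2\kappa + \frac{\epsilon}{2M}, \\
\|[y_j,a]\|_{\tau}^2 - \|[y,a]\|_{\tau}^2 &\leq
2\kappa + \frac{\epsilon^2}{4M} .
\end{align*}
By summing over $j$ we find that $y_M$ satisfies the three displayed
inequalities of the lemma.

To estimate the fourth moment we expand:
$$
\tau(y_j^4) = \tau(y^4) + 4\tau(dy^3) + 4\tau(d^2y^2) + 2\tau(dydy) +
4\tau(d^3y) + \tau(d^4).
$$
The Cauchy-Schwarz inequality gives $|\tau(dydy)| \leq \tau(d^2y^2)$ and
$2|\tau(d^3y)| \leq \tau(d^2y^2) + \tau(d^4)$. Hence
$$
\tau(y_j^4) \leq \tau(y^4) + 4\kappa + \frac{8}{M}\tau(h^2y^2) +
\frac{3C^4}{M^2} .
$$
By (\ref{h2}),
$$
\tau(h^2y^2) \leq \tau(y^2) + \|y^2\|_{\tau} + \kappa \leq
2\tau(y^4)^{1/2} + \kappa \leq 1 + \tau(y^4) + \kappa .
$$
Since $12\kappa + 3C^4M^{-2} \leq M^{-1}$ we conclude that
$$
1 + \tau(y_j^4) \leq \left(1 + \frac{9}{M}\right)
\left(1 + \tau(y_{j-1}^4)\right),
$$
and consequently $\tau(y_M^4) \leq \exp(9)$.
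\end{proof}

\begin{lemma}\label{exp} Let $b,c \in B$ with $b = b^*$, and let
$\tau \in T(B)$. Then $\|[e^{ib},c]\|_{\tau} \leq \|[b,c]\|_{\tau}$. If also
$c = c^*$, then
$\|e^{i(b+c)} - e^{ib}e^{ic}\|_{\tau} \leq \|[b,c]\|_{\tau}$.
\end{lemma}

\begin{proof} The derivative of $t \mapsto e^{itb}ce^{-itb}$ is
$ie^{itb}[b,c]e^{-itb}$, and integration over $[0,1]$ gives the first
estimate. The derivative of $t \mapsto e^{-it(b+c)}e^{itb}e^{itc}$ is
$ie^{-it(b+c)}[e^{itb},c]e^{itc}$, so the second estimate follows from the
first.
\end{proof}

\emph{Proof of Theorem \ref{main}}. We will deduce the theorem from the
following

\begin{assert}\label{haar} Let $F \subseteq B$ be a finite set of
contractions, and let $k_0 \in \mathbb N$ and $\epsilon > 0$. There is a
unitary $W \in B$ such that $\|[W,a]\|_{\tau} \leq \epsilon$ and
$|\tau(W^ka)| \leq \epsilon$ for all $a \in F$, all $\tau \in T(B)$ and all
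integers $k$ with $1 \leq |k| \leq k_0$.
\end{assert}

Suppose that this has been established. Since $B$ is separable there is then
a sequence $\{W_j\}$ of unitaries such that $\|[W_j,a]\|_{\tau} \to 0$ and
$\tau(W_j^ka) \to 0$, uniformly in $\tau$, for all $a \in B$ and all
$k \neq 0$. It follows that
\begin{equation}\label{limit}
\|[\psi(W_j),a]\|_{\tau} \to 0 \quad \text{and} \quad
\tau\left(\psi(W_j)a\right) \to \tau(a)\int_{\mathbb T}\psi,
\end{equation}
uniformly in $\tau$, when $\psi$ is a trigonometric polynomial and the
integral is taken with respect to normalised Lebesgue measure. By uniform
approximation (\ref{limit}) holds for all $\psi \in C(\mathbb T)$. Let $F$,
$m$ and $\epsilon$ be as in Definition \ref{gamma}. Divide $\mathbb T$ into
$m$ arcs of equal length, and let $\psi_i : \mathbb T \to [0,1]$ be a
continuous function which is supported in the interior of the $i$'th arc. We
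choose $\psi_i$ equal to $1$ on so much of the arc that
$\int (\psi_i - \psi_i^2)^2 < \epsilon^2$ and
$\|a\|\left|\int\psi_i - \frac{1}{m}\right| < \epsilon$ for all $a \in F$. The
elements $p_i = \psi_i(W_j)$ are mutually orthogonal positive contractions.
By applying (\ref{limit}) to $\psi_i$ and to $(\psi_i - \psi_i^2)^2$ we see
that they meet the requirements of Definition \ref{gamma} when $j$ is large.

\smallskip

We turn to the proof of Assertion \ref{haar}. Choose $R > 0$ such that
$\exp(-R^2/2) \leq \epsilon/2$, and set
$I = \{kR : k \in \mathbb Z, \ 1 \leq |k| \leq k_0\}$ and $t_0 = k_0R$. Let
$n \geq t_0^2$ be a natural number. We define self-adjoint elements
$Y_0 = 0, Y_1, \dots, Y_n$ by
$$
Y_j = Y_{j-1} + n^{-1/2}y_j,
$$
where $y_j$ is obtained from Lemma \ref{fourth}, applied with tolerance
$n^{-2}$ to the finite set
$$
F \cup \{Y_{j-1}\} \cup \left\{e^{itY_{j-1}}a : \ t \in I, \ a \in F\right\}.
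$$
Fix $t \in I$, $a \in F$ and $\tau \in T(B)$, and write
$b = e^{itY_{j-1}}a$. By Lemma \ref{exp},
$$
\left|\tau\left(e^{itY_j}a\right) -
\tau\big(e^{itn^{-1/2}y_j}b\big)\right| \leq t_0^2n^{-2} .
$$
For real $s$ one has $|e^{is} - 1 - is + s^2/2| \leq |s|^3$. Since
$\tau(|y_j|^3) \leq \tau(y_j^4)^{3/4} \leq \exp(9)$, $|\tau(y_jb)| \leq n^{-2}$
and $|\tau(y_j^2b) - \tau(b)| \leq n^{-2}$, this yields
$$
\Big|\tau\big(e^{itn^{-1/2}y_j}b\big) -
\Big(1 - \frac{t^2}{2n}\Big)\tau(b)\Big| \leq
(t_0 + t_0^2)n^{-2} + \exp(9)\,t_0^3n^{-3/2} .
$$
Thus
$$
\left|\tau\left(e^{itY_j}a\right)\right| \leq
\Big(1 - \frac{t^2}{2n}\Big)\left|\tau\left(e^{itY_{j-1}}a\right)\right| +
Dn^{-3/2},
$$
where $D = t_0 + 2t_0^2 + \exp(9)t_0^3$ does not depend on $n$. By iteration,
$$
\left|\tau\left(e^{itY_n}a\right)\right| \leq
\Big(1 - \frac{t^2}{2n}\Big)^n + Dn^{-1/2} \leq
\frac{\epsilon}{2} + Dn^{-1/2} .
$$
Furthermore $\|[Y_n,a]\|_{\tau} \leq n^{-3/2}$, so that
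$\|[e^{iRY_n},a]\|_{\tau} \leq Rn^{-3/2}$ by Lemma \ref{exp}. When $n$ is
large enough the unitary $W = e^{iRY_n}$ has therefore the properties stated
in Assertion \ref{haar}, and the theorem is proved. \qed

\end{document}
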